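# A linear hyperbolic group that is not discrete in any connected Lie group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a torsion-free Gromov hyperbolic group that is linear over $\mathbb R$ but is not isomorphic to a discrete subgroup of any connected Lie group. In particular, it has no Anosov representation and is not linear over $\mathbb Z$. We also construct a linear hyperbolic group that embeds in no compact Lie group.

## 1. Introduction

Tholozan and Tsouvalas [TT] asked whether there is a linear hyperbolic group with no discrete faithful representation into any real linear group. Even the existence of a linear hyperbolic group with no Anosov representation has been open; see [BPS, Remark 3.6] and [DeT, Question 1.1]. The 2026 papers [DT2, DT3] treat these problems as open and propose candidates.

The best previous results are the following.

* Non-linear hyperbolic groups exist [MK, CST].
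* There is a linear hyperbolic group that is not discrete in any Lie group of **real rank one** [TT].
* There are linear hyperbolic groups that are not discrete in any finite product of rank one groups [DT1]. These examples do admit Anosov representations in higher rank, as do the one-ended examples of [DeT].
* In the positive direction, all cubulated hyperbolic groups admit Anosov representations [DFWZ].

We answer both questions, with no restriction on rank or dimension.

**Theorem A.** *There are a torsion-free hyperbolic group $\Lambda$ and an element $b\in\Lambda\smallsetminus\{1\}$ such that:*

1. *$\Lambda$ has a faithful finite-dimensional real representation.*
2. *If $\rho:\Lambda\to \mathrm{GL}_d(\mathbb C)$ has discrete image, for any $d$, then $\rho(b)$ has finite order.*
3. *No finite-index subgroup of $\Lambda$ is isomorphic to a discrete subgroup of a Lie group with finitely many components.*

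Thus no linear representation of $\Lambda$ is a quasi-isometric embedding, and $\Lambda$ has no Anosov representation. By restriction of scalars, $\Lambda$ is not linear over the ring of integers of any number field.

Douba and Tsouvalas also note in [DT2] that they know of no linear hyperbolic group that fails to embed in a compact Lie group. The same method gives one.

**Theorem B.** *There is a torsion-free hyperbolic group that is linear over $\mathbb R$ and does not embed in any compact Lie group.*

### The method

We start from the idea of Tsouvalas [Ts]. When a group contains a superrigid rank one lattice, its relations can carry the rigidity of the lattice to other elements, and so control their size in every representation. In [Ts] this gives lower bounds for fiber products. Here we use it to obtain upper bounds. As in [TT], we compare several lattices through shared cyclic subgroups.

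Superrigidity implies that rational linear relations among logarithms of suitable lattice elements persist in every representation. We place nine elements in a $3\times3$ grid. Five lattices of $\mathrm{Sp}(2,1)$ impose the same linear relation on the three rows and on two of the columns. The relation then holds on the third column, to which no lattice is attached.

We identify the third column with $b,\ u^2bu^{-2},\ u^3bu^{-3}$ in a free group $\langle u,b\rangle$. The relation becomes a linear recurrence, and it forces the conjugates $u^nb^mu^{-n}$, $n\ge0$, to stay bounded for some $m\geq1$. The grid nevertheless has a one-parameter deformation, which we use to prove linearity.

All representations below are finite-dimensional.

## 2. Amalgams

Let $C$ be a group with subgroups $H_1,\dots,H_r$, and let $A_i$ be a group containing $H_i$. The *star amalgam* with centre $C$ and leaves $A_i$ is obtained by amalgamating each $A_i$ to $C$ along $H_i$. It is torsion-free if $C$ and all $A_i$ are. A subgroup $H<G$ is *malnormal* if $H\cap gHg^{-1}=1$ for all $g\notin H$.

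**Theorem 2.1** ([BF]; see [IK] for this formulation). *Consider a finite graph of hyperbolic groups whose edge groups are finitely generated and undistorted in the adjacent vertex groups. Suppose that the segments of the Bass–Serre tree with non-trivial pointwise stabilizer have bounded length. Then the fundamental group is hyperbolic.*

For a subgroup $H<\Lambda$, an *$H$-test on $\Lambda$* is a function
$$g\longmapsto \xi\big((\pi(g)-1)f\big),$$
where $\pi$ is a real representation of $\Lambda$, and the vector $f$ and the covector $\xi$ are both fixed by $H$. Taking direct sums shows that the $H$-tests form a vector space.

The next lemma is a version with several leaves of a criterion of Douba and Tsouvalas [DT2, Theorem 2.1], in the tradition of Shalen [Sh].

**Lemma 2.2.** *Let $\Lambda$ be a countable star amalgam. Suppose that some real representation of $\Lambda$ is injective on $C$. Suppose also that, for each $i$, there are finitely many $H_i$-tests on $\Lambda$ with no common zero in $(C\cup A_i)\smallsetminus H_i$. Then $\Lambda$ is linear over $\mathbb R$.*

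*Proof.* By countability, a generic linear combination of the given tests is a single $H_i$-test $\varphi_i$ with no zero in $(C\cup A_i)\smallsetminus H_i$. Let it be given by $(\pi_i,f_i,\xi_i)$.

Let $\pi$ be the direct sum of the $\pi_i$, a representation injective on $C$, and a trivial representation with basis $z_1,\dots,z_r$. Put
$$\hat f_i=f_i+z_i,\qquad \hat\xi_i=\xi_i-\xi_i(f_i)z_i^*+\sum_{j\ne i}z_j^*.$$
Then $\hat\xi_i(\pi(g)\hat f_j)$ equals $\varphi_i(g)$ if $i=j$, and equals $1$ otherwise. The operator $N_i=\hat f_i\otimes\hat\xi_i$ has square zero and commutes with $\pi(H_i)$. So for $y\in\mathbb R$ we can define a representation $\pi_y$ of $\Lambda$ by
$$\pi_y|_C=\pi|_C,\qquad \pi_y(\gamma)=(1+yN_i)\pi(\gamma)(1-yN_i)\quad(\gamma\in A_i).$$

Write an element $g\notin C$ as $c_0\gamma_1c_1\cdots\gamma_nc_n$, with $c_j\in C$, $\gamma_j\in A_{i_j}$ and $n\geq1$ minimal. Then $\gamma_j\notin H_{i_j}$, and $c_j\notin H_{i_j}$ whenever $i_j=i_{j+1}$. The coefficient of $y^{2n}$ in $\pi_y(g)$ is the non-zero operator $\pi(c_0)\hat f_{i_1}\otimes\hat\xi_{i_n}\pi(c_n)$ multiplied by
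$$(-1)^n\prod_{j=1}^n\varphi_{i_j}(\gamma_j)\prod_{j=1}^{n-1}\hat\xi_{i_j}\big(\pi(c_j)\hat f_{i_{j+1}}\big)\neq0.$$
Hence $\pi_y(g)=1$ for only finitely many $y$. It follows that $\pi_y$ is faithful for all but countably many $y$. ∎

## 3. An arithmetic building block

### 3.1. Notation

Let $k=\mathbb Q(\sqrt2)$ and $\mathcal O=\mathbb Z[\sqrt2]$, and let $\sigma$ be the non-trivial automorphism of $k$. Consider the multiplicative group
$$T=\{\alpha+\beta\, 2^{1/4}:\ \alpha,\beta\in k,\ \alpha^2-\sqrt2\beta^2=1\}.$$
For an integer $m\geq1$, let $T(m)$ be the subgroup where $\alpha-1,\beta\in m\mathcal O$. By Dirichlet's unit theorem, $T(1)\cong\{\pm1\}\times\mathbb Z$. Each $T(m)$ has finite index in $T(1)$.

For a Euclidean space $E$, put $V(E)=\mathbb Rv\oplus E$, with the form
$$\langle sv+e,\ s'v+e'\rangle=-\sqrt2\,ss'+e\cdot e'.$$
Let $\mathcal H(E)$ be the real hyperbolic space of negative lines in $V(E)$, with base point $o=\mathbb Rv$. Let $v^*$ be the $v$-coordinate. Linear forms on $E$ are extended by zero on $v$, and $e^\flat$ denotes the form $e'\mapsto e\cdot e'$.

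For $\lambda=\alpha+\beta\,2^{1/4}\in T$, and for $e\in E$ and $\eta\in E^*$ with $\eta(e)=1$, define
$$t_\lambda(e,\eta)=1+(\alpha-1)(v\otimes v^*+e\otimes\eta)+\beta(\sqrt2\,e\otimes v^*+v\otimes\eta).\tag{1}$$
The map $\lambda\mapsto t_\lambda(e,\eta)$ is a homomorphism $T\to\mathrm{GL}(V(E))$. If $|e|=1$ and $\lambda>1$, then $t_\lambda(e,e^\flat)$ is a translation of length $\log\lambda$ along the line $\ell_e=\mathcal H(\mathbb Re)$.

A *marked plane* is a Euclidean plane $P$ with a finite family of unit vectors $(p_i)_{i\in S}$, $|S|\geq2$, such that
$$p_i\cdot p_j\in k,\qquad |p_i\cdot p_j|<1,\qquad|\sigma(p_i\cdot p_j)|<1\qquad(i\ne j).$$
Fix a marked plane. Use $v$ and two of the $p_i$ as a basis of $V(P)$, and let $Q\in M_3(k)$ be its Gram matrix. All the $p_i$ are $k$-rational in this basis. The conjugate $Q^\sigma$ is positive definite, so $V(P)$ has no non-zero $k$-rational null vector.

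Let $\mathbb H$ denote Hamilton's quaternions. For $n\ge3$ put
$$\Gamma(n)=\{g\in \mathrm{GL}_3(\mathcal O[\mathbf i,\mathbf j]):\ g^*Qg=Q,\ g\equiv1 \bmod n\},\qquad \Sigma(n)=\Gamma(n)\cap M_3(k).$$
These are torsion-free cocompact arithmetic lattices in $\mathrm{Sp}(Q)\cong\mathrm{Sp}(2,1)$ and $\mathrm{SO}(Q)\cong\mathrm{SO}(2,1)$, respectively [Mo, Chapters 5–6].

We use two published results.

**Superrigidity** (Corlette [Co] and Gromov–Schoen [GS]; see [Mo, Chapter 16]). *Let $\Gamma$ have finite index in $\Gamma(n)$, and let $\rho:\Gamma\to\mathrm{GL}_d(\mathbb C)$ be a representation. There is a continuous representation $\psi$ of $\mathrm{Sp}(Q)\times\mathrm{Sp}(Q^\sigma)\cong \mathrm{Sp}(2,1)\times\mathrm{Sp}(3)$ such that $\rho(\gamma)=\psi(\gamma,\gamma^\sigma)$ on a finite-index subgroup of $\Gamma$.*

**Chevalley's theorem** [Ch, Théorème 1]. *Let $U$ be a finitely generated multiplicative subgroup of a number field, and let $m,m'\ge1$. There is an integer $q\ge1$, prime to $m'$, such that every element of $U$ congruent to $1$ modulo $q$ is an $m$-th power in $U$.*

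### 3.2. Choosing the level

Write $t_i(\lambda)=t_\lambda(p_i,p_i^\flat)$ and $\ell_i=\ell_{p_i}$.

**Lemma 3.1.** *For every $R>0$ there are $n\geq3$ and $\lambda\in T(1)$, $\lambda>1$, such that $\Sigma=\Sigma(n)$ contains the elements $a_i=t_i(\lambda)$, $i\in S$, and:*

*(a) $\operatorname{dist}(o,\gamma o)>R$ for all $\gamma\in\Sigma\smallsetminus\{1\}$;*

*(b) if $\gamma\in\Sigma$, $i,j\in S$ and $\operatorname{dist}(\ell_i,\gamma\ell_j)\le R$, then $\gamma\in\langle a_i\rangle\langle a_j\rangle$.*

*Proof.* Property (a) holds for all large $n$, because only finitely many elements of $\mathrm O(Q;\mathcal O)$ move $o$ by at most $R$.

*Step 1: a factorization over $k$.* Choose a non-zero $k$-rational vector $\nu_i\in P$ orthogonal to $p_i$. Its stabilizer in $\mathrm{SO}(Q;k)$ is $t_i(T)$.

Suppose that $\gamma\in\Sigma(n)$ and $\operatorname{dist}(\ell_i,\gamma\ell_j)\le R$. Then $|\langle\nu_i,\gamma\nu_j\rangle|\le|\nu_i||\nu_j|\cosh R$. The Galois conjugate of $\langle\nu_i,\gamma\nu_j\rangle$ is also bounded independently of $\gamma$, since $Q^\sigma$ is definite. The number $\langle\nu_i,(\gamma-1)\nu_j\rangle$ lies in $n$ times a fixed fractional ideal. So for all large $n$,
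$$\langle\nu_i,\gamma\nu_j\rangle=\langle\nu_i,\nu_j\rangle.$$

If $i=j$, this says that $\gamma\nu_i-\nu_i$ is null. It is therefore zero, and $\gamma\in t_i(T)$.

If $i\ne j$, write $\nu_j=c\nu_i+c'p_i$ with $c,c'\in k$ and $c'\ne0$. Then $\gamma\nu_j=c\nu_i+c'w$, where $w\in kv+kp_i$ and $\langle w,w\rangle=1$. Thus $w=t_i(\lambda_1)p_i$ for some $\lambda_1\in T$, and $t_i(\lambda_1)^{-1}\gamma$ fixes $\nu_j$. Hence
$$\gamma=t_i(\lambda_1)t_j(\lambda_2),\qquad\lambda_1,\lambda_2\in T,\quad i\neq j.\tag{2}$$
An element of $t_i(T)$ also has this form, with $\lambda_2=1$ and any $j\neq i$.

*Step 2: denominators.* There is an integer $m_0\geq1$ such that, for all $m\geq3$:

* $t_i(T(m_0m))\subset\Sigma(m)$;
* if $\gamma\in\Sigma(m_0m)$ has the form (2), then $\lambda_1,\lambda_2\in T(m)$.

The first assertion follows from (1). For the second, write $\lambda_1=\alpha+\beta\,2^{1/4}$. Then
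$$(\gamma-1)\nu_j=(p_i\cdot\nu_j)\big((\alpha-1)p_i+\beta v\big),\qquad p_i\cdot\nu_j\ne0.$$
So $\alpha-1$ and $\beta$ are fixed $k$-linear functions of $\gamma-1$. The same argument applied to $\gamma^{-1}$ handles $\lambda_2$.

*Step 3: the level.* Apply Chevalley's theorem to $T(1)$, with exponent $2[T(1):T(m_0^2)]$. We obtain $q$ prime to $m_0$ such that $T(q)$ consists of positive numbers and lies in $T(m_0^2)$. Replacing $q$ by a multiple prime to $m_0$, we may take it as large as we wish.

The group $T(q)=T(m_0^2q)$ is then infinite cyclic. Let $\lambda>1$ be its generator, and put $n=m_0q$. By Step 2, $a_i\in\Sigma(n)$, and $\lambda_1,\lambda_2$ in (2) are powers of $\lambda$. This proves (b). ∎

**Lemma 3.2.** *The group $\Sigma$ is malnormal and undistorted in some finite-index subgroup $\Gamma$ of $\Gamma(n)$.*

*Proof.* The group $\Sigma$ acts cocompactly on a totally geodesic real plane $Y$ in the quaternionic hyperbolic plane, so it is undistorted. Each of its non-trivial elements has a unique axis, which lies in $Y$.

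If $g\in\Gamma(n)$ and $\Sigma\cap g\Sigma g^{-1}\ne1$, then $gY$ meets $Y$. By properness and cocompactness, such $g$ lie in finitely many double cosets $\Sigma g_s\Sigma$. Each representative $g_s\notin\Sigma$ has an entry outside $\mathcal O$, so it lies outside $\Sigma\,\Gamma(nm)$ for large $m$. Take $\Gamma=\Sigma\,\Gamma(nm)$. ∎

### 3.3. Logarithms

Write the number $\lambda$ of Lemma 3.1 as $\alpha+\beta\,2^{1/4}$. Put $\tau=\log\lambda$, and choose $\tau'\in\mathbb R$ with
$$e^{\sqrt{-1}\,\tau'}=\sigma(\alpha)+\sqrt{-1}\,\sigma(\beta)2^{1/4}.$$
The right side is a Galois conjugate of $\lambda$, so it is not a root of unity. Therefore, for each $m\ge1$, the map $z\mapsto e^{mz}$ is injective on
$$\Omega=\mathbb Z\tau+\mathbb Z\sqrt{-1}\,\tau'.$$

For $g\in\mathrm{GL}_d(\mathbb C)$, write $\operatorname{Log}g=L$ if $L$ is diagonalizable, its eigenvalues lie in $\Omega$, and $g^m=\exp(mL)$ for some $m\ge1$. By the injectivity just noted, such an $L$ is unique if it exists. Consequently $\operatorname{Log}$ commutes with conjugation. If $\operatorname{Log}g=0$, then $g$ has finite order.

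**Lemma 3.3.** *Let $\rho:\Gamma\to\mathrm{GL}_d(\mathbb C)$ be a representation. Then $L_i=\operatorname{Log}\rho(a_i)$ exists for each $i\in S$. Moreover:*

*(a) if $\sum c_ip_i=0$ with $c_i\in\mathbb Q$, then $\sum c_iL_i=0$;*

*(b) if $\rho$ is unitary, then the $L_i$ are skew-Hermitian, and there is $K\geq0$ such that $-\operatorname{tr}(L_iL_j)=K\,\sigma(p_i\cdot p_j)$ for all $i,j$.*

*Proof.* Put $X_i=\sqrt2\,p_i\otimes v^*+v\otimes p_i^\flat\in M_3(k)$. By (1),
$$a_i=\exp(2^{-1/4}\tau X_i),\qquad a_i^\sigma=\exp(2^{-1/4}\tau'X_i^\sigma).$$
Take $\psi$ from superrigidity, and define
$$L_i=\tau\, d\psi(2^{-1/4}X_i,0)+\tau'\,d\psi(0,2^{-1/4}X_i^\sigma).\tag{3}$$

The matrices $2^{-1/4}X_i$ and $2^{-1/4}X_i^\sigma$ are diagonalizable, with eigenvalues $0,\pm1$ and $0,\pm\sqrt{-1}$ respectively. Both Lie algebras complexify to $\mathfrak{sp}_6(\mathbb C)$, whose irreducible representations all occur in tensor powers of the standard one. So the two summands in (3) are commuting diagonalizable matrices, with eigenvalues in $\mathbb Z\tau$ and $\mathbb Z\sqrt{-1}\,\tau'$ respectively. Also $\rho(a_i)^m=\exp(mL_i)$ for some $m\geq1$. Thus $L_i=\operatorname{Log}\rho(a_i)$.

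Formula (3) is $\mathbb Q$-linear in $p_i$, which proves (a).

Suppose that $\rho$ is unitary. Then $L_i$ has imaginary eigenvalues and the same eigenspaces as $\rho(a_i)^m$. Hence it is skew-Hermitian, and the first summand in (3) vanishes. The trace form of $d\psi$ on the absolutely simple Lie algebra $\mathfrak{sp}(Q^\sigma)$ is a multiple of the standard trace form. Since $\operatorname{tr}(X_iX_j)=2\sqrt2\,p_i\cdot p_j$, we obtain (b), with $K=-\operatorname{tr}(L_i^2)\ge0$. ∎

## 4. Gluing surfaces

A *configuration* modelled on a marked plane $P$ consists of:

* a Euclidean space $E$;
* a finite spanning set $\mathcal E\subset E$ of pairwise linearly independent unit vectors, with inner products in $k$;
* finitely many linear isometric embeddings $I:P\to E$, called *blocks*, such that $\mathcal E$ is the set of all the vectors $I(p_i)$.

Write $e\in I$ if $e=I(p_i)$ for some $i$. Put
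$$E_I=I(P),\qquad V_I=V(E_I),\qquad Y_I=\mathcal H(E_I).$$
For distinct blocks $I,J$, we require that $E_I\cap E_J$ be zero or be spanned by a vector $e$ with $e\in I$ and $e\in J$. The vectors $v$ and $\mathcal E$ define a $k$-structure on $V(E)$.

Given $R$, take $\Sigma<\Gamma$ from Lemmas 3.1 and 3.2, and a copy $\Sigma_I<\Gamma_I$ for each block. Label the element $a_i$ of $\Sigma_I$ by the vector $I(p_i)$. The *group of the configuration*, denoted $C$, is the free product of the $\Sigma_I$ with equally labelled elements identified. Let $a_e\in C$ be the element labelled $e$.

Let $\Sigma_I$ act on $V_I$ through $I$, and trivially on $V_I^\perp$. Then $a_e$ acts as $t_\lambda(e,e^\flat)$, whichever block is used. This defines a $k$-rational representation
$$h:C\to \mathrm O(V(E)).$$

The following is a combination argument of the kind found in [Gi, BC].

**Proposition 4.1.** *If $R$ is large enough in terms of the configuration, then:*

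*(a) $C$ is the star amalgam whose centre is the free group on $\{a_e\}_{e\in\mathcal E}$ and whose leaves $\Sigma_I$ are attached along $\langle a_e:e\in I\rangle$. In particular, $C$ is torsion-free.*

*(b) The orbit map $g\mapsto h(g)o$ is an injective quasi-isometric embedding. In particular, $h$ is faithful and $C$ is hyperbolic.*

*(c) $h(g)Y_I\cap Y_I=\varnothing$ for all $g\in C\smallsetminus\Sigma_I$.*

*Proof.* The elements $a_i\in\Sigma$ translate by more than $R$ along fixed distinct lines through $o$. For large $R$, ping-pong shows that they freely generate a free group. This gives (a).

*Step 1: a complex.* Let $M=\Sigma\backslash\mathcal H(P)$, a closed hyperbolic surface. Lemma 3.1(b) implies that $\ell_i$ has stabilizer $\langle a_i\rangle$, and that:

> $(*)$ If a translate of $\ell_i$ and a translate of $\ell_j$ are within distance $R$, then they are $\gamma\ell_i$ and $\gamma\ell_j$ for a single $\gamma\in\Sigma$.

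So the $\ell_i$ project to simple closed geodesics that meet only at the image of $o$. They form an embedded rose in $M$.

Take a rose with one oriented petal of length $\tau$ for each $e\in\mathcal E$. For each block $I$, attach a copy $M_I$ of $M$ along the petals $e\in I$. Call the resulting compact piecewise hyperbolic complex $Z$. Each $M_I$ embeds in $Z$, and $M_I\cap M_J$ is the image of $Y_I\cap Y_J$. By van Kampen's theorem, $\pi_1Z=C$.

Let $(\widetilde Z,\tilde o)$ be the universal cover, with its path metric. Put $Y=\bigcup_I Y_I$. The covering maps $Y_I\to M_I$ lift compatibly to a map $\iota:Y\to\widetilde Z$ with $\iota(o)=\tilde o$. Define
$$\operatorname{dev}:\widetilde Z\to\mathcal H(E),\qquad \operatorname{dev}(g\,\iota(y))=h(g)y.$$

To check that this is well defined, suppose $g\iota(y)=g'\iota(y')$ with $y\in Y_I$ and $y'\in Y_J$. The points $y,y'$ have the same image in $M_I\cap M_J$. So $y=\gamma z$ and $y'=\gamma'z$ for some $z\in Y_I\cap Y_J$, $\gamma\in\Sigma_I$ and $\gamma'\in\Sigma_J$. The deck action is free, so $g\gamma=g'\gamma'$. Hence $h(g)y=h(g')y'$.

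Call the sets $g\iota(Y_I)$ *sheets*, the sets $g\iota(\ell_e)$ *lines*, and the points $g\tilde o$ *vertices*. The sheets $g\iota(Y_I)$ are the components of the preimage of $M_I$, and $\iota(Y_I)$ has stabilizer $\Sigma_I$. The map $\operatorname{dev}$ identifies each sheet with a hyperbolic plane, and is $1$-Lipschitz.

The sheets through $\tilde o$ are exactly the $\iota(Y_J)$. The sheets through a non-vertex point of $\iota(\ell_e)$ are exactly the $\iota(Y_J)$ with $e\in J$. Any two points of $\widetilde Z$ are joined by a geodesic made of finitely many segments, each in a sheet [BH, I.7.19]. We use only such geodesics, and call the points where the sheet changes *break points*. Break points lie on lines.

*Step 2: constants independent of $R$.* There is $\kappa$, depending only on the configuration, with the following property. Let $Y',Y''$ be any two of the subspaces $Y_I$, $\ell_e$. For all $y'\in Y'$ and $y''\in Y''$ there is $z\in Y'\cap Y''$ with
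$$\operatorname{dist}(y',z)+\operatorname{dist}(z,y'')\le \operatorname{dist}(y',y'')+\kappa.\tag{4}$$

Indeed, by thinness of the triangle $oy'y''$, some point of $[y',y'']$ is uniformly close to both $Y'$ and $Y''$. A point at distance $r$ from $o$ in the unit direction $w$ has distance $\operatorname{arsinh}(\sinh r\cdot\operatorname{dist}(w,E'))$ from $\mathcal H(E')$. For fixed linear subspaces, $\operatorname{dist}(w,E'\cap E'')$ is at most a constant times $\operatorname{dist}(w,E')+\operatorname{dist}(w,E'')$. So our point is uniformly close to $Y'\cap Y''$, which gives (4).

The local-to-global principle [CDP, Chapter 3, Théorème 1.4] provides constants $D,A,B$, depending only on $\kappa$, with the following property. If a path $c$ in $\mathcal H(E)$ is a $(1,\kappa)$-quasigeodesic on every interval of length at most $D$, then
$$\operatorname{dist}(c(s),c(t))\ge |s-t|/A-B\quad\text{for all }s,t.$$
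Enlarge $D$ so that $D\ge AB$, and take $R\ge2D+\kappa$.

*Step 3: the $R$-ball about $\tilde o$ lies in $\iota(Y)$.* Follow a geodesic of length at most $R$ starting at $\tilde o$. Its first sheet is some $\iota(Y_I)$.

Suppose it reaches a break point $\iota(y)$ while in a sheet $\iota(Y_I)$. Then $\operatorname{dist}(o,y)\le R$, and $y\in\gamma\ell_e$ for some $\gamma\in\Sigma_I$ and $e\in I$. Since $o\in\ell_e$, property $(*)$ gives $\gamma\ell_e=\ell_e$. If $\iota(y)$ is a vertex, then $y=o$ by Lemma 3.1(a). In either case the next sheet is some $\iota(Y_J)$. The claim follows by induction.

*Step 4: every geodesic of length at most $D$ lies in a translate of $\iota(Y)$.* If the geodesic comes within $D+\kappa$ of a vertex, apply Step 3.

Otherwise each break point lies on a unique line. Two consecutive break points lie in a common sheet, at distance at most $D$. If their lines were different, they would cross at a vertex, by $(*)$. By (4), that vertex would be within $D+\kappa$ of the geodesic, a contradiction. So all break points lie on one line $g\iota(\ell_e)$, and the geodesic lies in $g\iota(Y)$. A geodesic with no break points lies in a single sheet.

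*Step 5: conclusion.* By Step 4 and (4), $\operatorname{dev}$ decreases distances by at most $\kappa$ on pairs of points at distance at most $D$. By Step 2, it is a quasi-isometric embedding.

Two points with the same image are at distance at most $AB\le D$. They therefore lie in one translate of $\iota(Y)$, on which $\operatorname{dev}$ is injective. So $\operatorname{dev}$ is injective.

Since $C$ acts freely, properly and cocompactly on $\widetilde Z$, we obtain (b). Distinct components of the preimage of $M_I$ are disjoint, which gives (c). ∎

From now on $R$ is this large. The next two lemmas supply tests. The use of a definite Galois conjugate for this purpose follows [DT2].

**Lemma 4.2.** *Let $\Pi_I$ be the orthogonal projection onto $V_I^\perp$. Then $\Pi_I(h(g)-1)\Pi_I\ne0$ for every $g\in C\smallsetminus\Sigma_I$.*

*Proof.* Suppose this operator vanishes. For a $k$-rational vector $\nu\in V_I^\perp$, the vector $w=h(g)\nu-\nu$ is $k$-rational and lies in $V_I$. Since $h(g)$ is an isometry, $w$ is null. Hence $w=0$. Thus $h(g)$ fixes $V_I^\perp$ and preserves $Y_I$, contradicting Proposition 4.1(c). ∎

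**Lemma 4.3.** *Let $\Lambda_0$ be a group containing $C$. Let $\Lambda$ be obtained by amalgamating each $\Gamma_I$ to $\Lambda_0$ along $\Sigma_I$. Let $V$ be a real representation of $\Lambda_0$ whose restriction to each $\Sigma_I$ is the sum of $V(P)$ and a trivial representation. Then:*

*(a) the representation $V\otimes_{\mathbb R}\mathbb H\cong V^{\oplus4}$ extends to $\Lambda$;*

*(b) for each $I$, there are two $\Sigma_I$-tests on $\Lambda$ with no common zero in $\Gamma_I\smallsetminus\Sigma_I$.*

*Proof.* Let $\Gamma_I$ act on the summand $V(P)\otimes\mathbb H=\mathbb H^3$ by left matrix multiplication, and trivially on the other summand. This extends the action of $\Sigma_I$, which proves (a).

Let $J$ be left multiplication by $\mathbf i$, or by $\mathbf j$, on the factor $\mathbb H$ of $V\otimes\mathbb H$. It commutes with $\Sigma_I$. So
$$g\longmapsto\operatorname{tr}(gJg^{-1}J^{-1})-4\dim V$$
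is a $\Sigma_I$-test, for the conjugation representation on $\operatorname{End}_{\mathbb R}(V\otimes\mathbb H)$.

Let $\gamma\in\Gamma_I$. On $\mathbb H^3=\mathbb R^{12}$, both $\gamma$ and $J$ are $k$-rational and preserve the quadratic form $z^*Qz$. The Galois conjugate of this form is positive definite. Hence their commutator has trace $12$ only if it is the identity.

If both tests vanish at $\gamma$, its entries therefore commute with $\mathbf i$ and $\mathbf j$. They then lie in $k$, so $\gamma\in\Sigma_I$. ∎

By (a), every test on $\Lambda_0$ defined using $V$ extends to a test on $\Lambda$.

## 5. Proof of Theorem A

### 5.1. The group

Let $\theta=\arccos(3/4)$ and $\mu=-2/3$. The polynomial
$$6z^3-5z^2+4=(2z^2-3z+2)(3z+2)\tag{5}$$
has roots $e^{\pm\sqrt{-1}\,\theta}$ and $\mu$. None is an algebraic integer, so none is a root of unity.

Let $P=\mathbb R^2$ and $p_n=(\cos n\theta,\sin n\theta)$ for $n\in\mathbb Z$. Mark $P$ by the vectors $p_i$ with $i\in S=\{0,2,3\}$. Their inner products are rational, and
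$$\sum_{i\in S}c_ip_i=0,\qquad(c_0,c_2,c_3)=(4,-5,6).$$

In $E=P\otimes P$, take the nine vectors $p_i\otimes p_j$, for $i,j\in S$. Write $a_{ij}$ for the corresponding group elements. There are six blocks: the three *rows* $w\mapsto p_i\otimes w$ and the three *columns* $w\mapsto w\otimes p_j$. Denote the column $j=3$ by $*$.

These six blocks form a configuration, with group $\widehat C$. The five blocks other than $*$ also form a configuration, with group $C$. Choose $R$ so that Proposition 4.1 applies to both. By part (a) of that proposition,
$$H=\langle a_{03},a_{23},a_{33}\rangle$$
is free on the three displayed generators, and $\widehat C=C*_H\Sigma_*$. In particular, $C\cap\Sigma_*=H$.

Let $W$ be the free group on $u,b$, and put $b_n=u^nbu^{-n}$. The $b_n$ freely generate the normal closure $W_0$ of $b$. Embed $H$ in $W$ by $a_{i3}\mapsto b_i$.

**Definition.** The group $\Lambda$ is the star amalgam with centre $C$ and six leaves: the group $W$, attached along $H$, and the five lattices $\Gamma_I$, $I\ne *$, attached along $\Sigma_I$.

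All vertex groups are torsion-free, so $\Lambda$ is torsion-free.

### 5.2. Hyperbolicity

All vertex groups are hyperbolic. Finitely generated subgroups of free groups and of closed surface groups are undistorted. So $H$ is undistorted in $W$ and in $\Sigma_*$. The orbit maps of $H$ and of the $\Sigma_I$ into $\mathcal H(E)$ are therefore quasi-isometric embeddings. It follows that these groups are undistorted in $C$. Each $\Sigma_I$ is undistorted and malnormal in $\Gamma_I$, by Lemma 3.2.

The subgroup $H$ is malnormal in $C$. Indeed, the axis of a non-trivial element of $H\cap gHg^{-1}$ lies in $Y_*\cap h(g)Y_*$. Proposition 4.1(c), applied to $\widehat C$, then gives $g\in\Sigma_*\cap C=H$.

Consider a segment of the Bass–Serre tree with non-trivial pointwise stabilizer. By malnormality, it has no interior vertex of type $\Gamma_I$, and no three consecutive vertices of types $W,C,W$. So its length is at most $4$. By Theorem 2.1, $\Lambda$ is hyperbolic.

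### 5.3. Indiscreteness

Let $\rho:\Lambda\to\mathrm{GL}_d(\mathbb C)$ be a representation. By Lemma 3.3, the matrices $L_{ij}=\operatorname{Log}\rho(a_{ij})$ exist and satisfy
$$\sum_jc_jL_{ij}=0\quad(i=0,2,3),\qquad\sum_ic_iL_{ij}=0\quad(j=0,2).$$
Computing $\sum_{i,j}c_ic_jL_{ij}$ by rows and by columns gives $\sum_ic_iL_{i3}=0$.

Let $L=\operatorname{Log}\rho(b)$, and let $\Phi$ be conjugation by $\rho(u)$. Then $\operatorname{Log}\rho(b_n)=\Phi^nL$. Since $a_{i3}=b_i$, we obtain
$$(6\Phi^3-5\Phi^2+4)L=0.$$
So $L$ lies in the sum of the eigenspaces of $\Phi$ for the three distinct roots of (5). These roots have modulus at most $1$. Hence $(\Phi^nL)_{n\ge0}$ is bounded.

Choose $m\geq1$ with $\rho(b)^m=\exp(mL)$. The elements
$$\rho(b_n)^m=\exp(m\Phi^nL),\qquad n\ge0,$$
lie in a compact subset of $\mathrm{GL}_d(\mathbb C)$. If $\rho(\Lambda)$ is discrete, two of them coincide. By uniqueness of logarithms, $\Phi^nL=\Phi^{n'}L$ for some $n\ne n'$. No root of (5) is a root of unity, so $L=0$. Thus $\rho(b)$ has finite order, which proves part 2.

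For part 3, suppose that a finite-index subgroup $\Lambda_1<\Lambda$ is discrete in a Lie group $G$ with finitely many components. Passing to finite-index subgroups, we may assume that $G$ is connected. The group $\Lambda_1$ is torsion-free and non-elementary hyperbolic, so its centre is trivial.

Suppose that $\gamma_n\in\Lambda_1$ and $\operatorname{Ad}\gamma_n\to1$. Every $g\in G$ is a product of exponentials, so $\gamma_ng\gamma_n^{-1}\to g$. By discreteness, $\gamma_n$ eventually commutes with a finite generating set of $\Lambda_1$. Hence $\gamma_n=1$ for large $n$.

So $\operatorname{Ad}|_{\Lambda_1}$ is discrete and faithful. The induced representation of $\Lambda$ is then discrete and faithful, contradicting part 2.

### 5.4. Linearity

We construct representations of $C$ and $W$ that depend on a real parameter $x$ and agree on $H$. Define a bilinear form on $P$ by
$$q_x(w,w')=w\cdot w'+x\det(w,w').$$
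Its determinant is $1+x^2$, so it is non-degenerate. Let $\omega_x$ be the five-dimensional representation of $H$ that is the sum of a two-dimensional trivial representation and the representation
$$b_i\longmapsto t_\lambda\big(p_i,\,q_x(p_i,\cdot)\big)\qquad(i\in S)$$
on $V(P)$.

**Step 1: deforming the grid.** Put
$$\delta(z,z')=\frac{\det(p_0,z)\det(p_2,z')}{\det(p_0,p_3)\det(p_2,p_3)}.$$
Then $\delta(p_0,p_0)=\delta(p_2,p_2)=0$ and $\delta(p_3,p_3)=1$. Define a bilinear form on $E=P\otimes P$ by
$$B_x(w\otimes z,\ w'\otimes z')=(w\cdot w')(z\cdot z')+x\det(w,w')\,\delta(z,z').$$
It restricts to the Euclidean inner product on $E_I$ for each $I\ne*$. It restricts to $q_x$ on $E_*$.

For each of the six blocks, let
$$U_I(x)=\{e\in E:B_x(E_I,e)=0\}.$$
Then $V(E)=V_I\oplus U_I(x)$. Let $\Pi_I(x)$ be the projection onto the second summand. It is a rational function of $x$ without real poles, and $\Pi_I(0)=\Pi_I$.

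For $I\ne*$, let $\Sigma_I$ act on $V_I$ as before, and trivially on $U_I(x)$. For $e\in I$, the element $a_e$ then acts as $t_\lambda(e,B_x(e,\cdot))$. This does not depend on $I$. We therefore obtain a representation $h_x$ of $C$, rational in $x$, with $h_0=h$. The decomposition $V_*\oplus U_*(x)$ shows that $h_x|_H\cong\omega_x$.

The entries of
$$g\longmapsto \Pi_I(x)\,(h_x(g)-1)\,\Pi_I(x)\tag{6}$$
are $\Sigma_I$-tests on $C$ when $I\ne*$, and $H$-tests when $I=*$.

At $x=0$, the representation $h_x$ is faithful. Also, by Lemma 4.2 for $\widehat C$, the matrix (6) is non-zero for every $g\in C\smallsetminus\Sigma_I$. For $I=*$, this set is $C\smallsetminus H$. These are countably many non-vanishing conditions on rational functions of $x$. So they all hold for every $x$ outside a countable set.

**Step 2: a representation of $W$.** Let $E'=P\oplus\mathbb R\oplus\mathbb R$. Let $u$ act on $V(E')$ by fixing $v$, rotating $P$ through $\theta$, and multiplying the last two coordinates by $\mu$ and $\mu^{-1}$. Put
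$$\varepsilon_n=(p_n,\mu^n,0),\qquad\eta_n(w,r,r')=q_x(p_n,w)+\mu^nr'.$$
Then $u\varepsilon_n=\varepsilon_{n+1}$ and $\eta_n\circ u^{-1}=\eta_{n+1}$. Moreover,
$$\eta_n(\varepsilon_m)=\cos((m-n)\theta)+x\sin((m-n)\theta).\tag{7}$$
Let $b$ act as $t_\lambda(\varepsilon_0,\eta_0)$. This defines a representation $h'_x$ of $W$, with $h'_x(b_n)=t_\lambda(\varepsilon_n,\eta_n)$.

By (5), $\sum_{i\in S}c_i\varepsilon_i=0$ and $\sum_{i\in S}c_i\eta_i=0$. So $p_i\mapsto\varepsilon_i$, $i\in S$, extends to a linear embedding $P\to E'$. On its image, $\eta_i$ restricts to $q_x(p_i,\cdot)$. The forms $\eta_0,\eta_2,\eta_3$ span a two-dimensional space, and $q_x$ is non-degenerate. Their common kernel in $E'$ is therefore a complement to this image, and $H$ fixes it pointwise. Thus $h'_x|_H\cong\omega_x$.

**Step 3: a sequence vanishing exactly on $S$.** Put
$$w_0=\Big(1,\frac{23}{27\sqrt7}\Big)\in P,\qquad s_n=\mu^n-w_0\cdot p_n.$$
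Direct calculation and (5) give
$$s_0=s_2=s_3=0,\qquad s_1=-\tfrac{44}{27},\qquad s_4=\tfrac{88}{81},\qquad 6s_{n+3}=5s_{n+2}-4s_n.$$
By induction from the recurrence, $s_n$ is a rational number of $3$-adic valuation $-n$ for every $n\ge4$. For $n<0$, we have $|\mu^n|\ge3/2>|w_0|$. Hence
$$s_n=0\iff n\in S.\tag{8}$$

**Step 4: an $H$-test on $W$.** Let $w_x\in P$ satisfy $q_x(w,w_x)=w\cdot w_0$ for all $w\in P$. Define a vector of $E'$ and a linear form on $E'$ by
$$f=(-w_x,0,1),\qquad\xi(w,r,r')=r-w_0\cdot w.$$
Then
$$\xi(\varepsilon_n)=\eta_n(f)=s_n,\qquad\xi(v)=v^*(f)=0.\tag{9}$$
By (1), (8) and (9), $H$ fixes both $f$ and $\xi$. So
$$\varphi_x(g)=\xi\big((h'_x(g)-1)f\big)$$
is an $H$-test on $W$. In particular, it is constant on double cosets of $H$.

Let $g\in W_0\smallsetminus H$. After multiplying on both sides by elements of $H$, we may write
$$g=b_{n_1}^{m_1}\cdots b_{n_r}^{m_r},\qquad r\geq1,\quad m_j\ne0,\quad n_j\ne n_{j+1},\quad n_1,n_r\notin S.$$
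Expand each factor $t_{\lambda^{m_j}}(\varepsilon_{n_j},\eta_{n_j})$ by (1). Its coefficient $\alpha$ is $\cosh(m_j\tau)$.

By (7) and (9), $\varphi_x(g)$ is a polynomial in $x$ of degree at most $r-1$. Powers of $x$ arise only from pairings $\eta_n(\varepsilon_m)$. A non-zero term of degree $r-1$ must therefore take the summand $\varepsilon_{n_j}\otimes\eta_{n_j}$ from every factor. So the coefficient of $x^{r-1}$ is
$$s_{n_1}s_{n_r}\prod_{j=1}^r\big(\cosh(m_j\tau)-1\big)\prod_{j=1}^{r-1}\sin\big((n_{j+1}-n_j)\theta\big).$$
This is non-zero, by (8) and the irrationality of $\theta/\pi$. Hence, for $x$ outside a countable set, $\varphi_x$ has no zero in $W_0\smallsetminus H$.

**Step 5: assembling the tests.** Fix $x$ outside the exceptional sets of Steps 1 and 4. Since $h_x|_H\cong h'_x|_H$, the two representations combine to give a representation $V$ of $\Lambda_0=C*_HW$.

By Lemma 4.3(a), $V^{\oplus4}$ extends to a representation of $\Lambda$, and this representation is injective on $C$. The tests constructed above thus extend to $\Lambda$. Let $\chi:\Lambda\to\mathbb R^\times$ be the character that sends $u$ to $2$ and is trivial on $b$, on $C$ and on all the $\Gamma_I$.

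In each row of the following table, the listed tests have no common zero in the listed set.

| Edge group | Set | Tests |
|---|---|---|
| $\Sigma_I$ | $C\smallsetminus\Sigma_I$ | entries of (6) for $I$ |
| $\Sigma_I$ | $\Gamma_I\smallsetminus\Sigma_I$ | Lemma 4.3(b) |
| $H$ | $C\smallsetminus H$ | entries of (6) for $*$ |
| $H$ | $W_0\smallsetminus H$ | $\varphi_x$ |
| $H$ | $W\smallsetminus W_0$ | $\chi-1$ |

By Lemma 2.2, $\Lambda$ is linear over $\mathbb R$. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

Mark a plane by two unit vectors with inner product $1/\sqrt2$. Choose unit vectors $e_1,e_2,e_3\in\mathbb R^3$ with all pairwise inner products equal to $1/\sqrt2$. They exist and form a basis, since the prescribed Gram matrix is positive definite.

The pairs $(e_1,e_2)$, $(e_2,e_3)$ and $(e_3,e_1)$ define a configuration with three blocks. Let $C'$ be its group, for $R$ large. Let $\Lambda'$ be the star amalgam with centre $C'$ and the three leaves $\Gamma_I$, attached along the $\Sigma_I$.

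The group $\Lambda'$ is torsion-free. Its edge groups are undistorted in the adjacent vertex groups and malnormal in the leaves. So $\Lambda'$ is hyperbolic by Proposition 4.1 and Theorem 2.1.

Apply Lemma 4.3 to the faithful representation $h$ of $C'$. Together with Lemma 4.2, this verifies the hypotheses of Lemma 2.2. So $\Lambda'$ is linear over $\mathbb R$.

Now let $\rho:\Lambda'\to\mathrm U(d)$ be a representation, and put $L_i=\operatorname{Log}\rho(a_{e_i})$. Apply Lemma 3.3(b) to the three leaves. The three constants $K$ agree, because any two blocks share a vector $e_i$ and $K=-\operatorname{tr}(L_i^2)$. Since $\sigma(1/\sqrt2)=-1/\sqrt2$,
$$0\le-\operatorname{tr}\big((L_1+L_2+L_3)^2\big)=(3-3\sqrt2)K.$$
As $K\geq0$, this forces $K=0$. So each $L_i$ vanishes, and $\rho(a_{e_i})$ has finite order. Thus $\rho$ is not faithful. Every compact Lie group embeds in a unitary group, so the theorem follows. ∎

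## References

[BC] M. Baker and D. Cooper, *A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds*, J. Topol. 1 (2008).

[BF] M. Bestvina and M. Feighn, *A combination theorem for negatively curved groups*, J. Differential Geom. 35 (1992); addendum, 43 (1996).

[BH] M. Bridson and A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[BPS] J. Bochi, R. Potrie and A. Sambarino, *Anosov representations and dominated splittings*, J. Eur. Math. Soc. 21 (2019).

[CDP] M. Coornaert, T. Delzant and A. Papadopoulos, *Géométrie et théorie des groupes*, Lecture Notes in Math. 1441, Springer, 1990.

[Ch] C. Chevalley, *Deux théorèmes d'arithmétique*, J. Math. Soc. Japan 3 (1951).

[Co] K. Corlette, *Archimedean superrigidity and hyperbolic geometry*, Ann. of Math. 135 (1992).

[CST] R. Canary, M. Stover and K. Tsouvalas, *New nonlinear hyperbolic groups*, arXiv:1806.02544.

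[DeT] S. Dey and K. Tsouvalas, *Anosov representations of amalgams*, arXiv:2504.21802.

[DFWZ] S. Douba, B. Fléchelles, T. Weisman and F. Zhu, *Cubulated hyperbolic groups admit Anosov representations*, Geom. Topol. 29 (2025).

[DT1] S. Douba and K. Tsouvalas, *Anosov groups that are indiscrete in rank one*, arXiv:2210.17549.

[DT2] S. Douba and K. Tsouvalas, *Matrix entries, unipotents, and linearity of amalgams*, arXiv:2603.23969.

[DT3] S. Douba and K. Tsouvalas, *On transversality in flag manifolds and linearity of amalgams*, arXiv:2607.28863.

[Gi] R. Gitik, *Ping-pong on negatively curved groups*, J. Algebra 217 (1999).

[GS] M. Gromov and R. Schoen, *Harmonic maps into singular spaces and p-adic superrigidity for lattices in groups of rank one*, Publ. Math. IHÉS 76 (1992).

[IK] I. Kapovich, *The combination theorem and quasiconvexity*, Internat. J. Algebra Comput. 11 (2001).

[MK] M. Kapovich, *Representations of polygons of finite groups*, Geom. Topol. 9 (2005).

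[Mo] D. Witte Morris, *Introduction to Arithmetic Groups*, Deductive Press, 2015.

[Sh] P. Shalen, *Linear representations of certain amalgamated products*, J. Pure Appl. Algebra 15 (1979).

[Ts] K. Tsouvalas, *Fiber products of rank 1 superrigid lattices and quasi-isometric embeddings*, arXiv:2111.11586.

[TT] N. Tholozan and K. Tsouvalas, *Linearity and indiscreteness of amalgamated products of hyperbolic groups*, arXiv:2112.05574.
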